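\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}

\title{\emph{Rational Homology Spheres \\ Bounding Topological $4$-Manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the compact oriented topological $4$-manifolds, with arbitrary fundamental group, that a given rational homology $3$-sphere can bound. We prove that the linking form does not classify rational homology spheres up to topological rational homology cobordism. The lens spaces of prime order generate a direct summand of infinite rank in the cobordism group, and the least second betti number of a coboundary can be arbitrarily large. We also prove that if the order of $H_1(M)$ is not a sum of two squares, then $M$ has infinite order. It follows that Levine's homomorphism from the knot concordance group to the algebraic concordance group does not split, and that the topological nonorientable $4$-genus of knots is unbounded.
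\end{abstract}

\section{Introduction}

For a rational homology $3$-sphere $M$, let $\beta(M)$ be the smallest second betti number of a compact oriented topological $4$-manifold with boundary $M$. No condition is placed on the fundamental group. Then $2\beta(M)$ is the smallest second betti number of a closed oriented $4$-manifold containing $M$ as a locally flat separating hypersurface. Also, $\beta(M)=0$ exactly when $M$ bounds a rational homology ball.

For example, $\beta(M)=0$ for every integral homology sphere, by Freedman \cite{F}. Boyer \cite{B} and Stong \cite{St} showed more generally that the linking form of $M$ alone decides which intersection pairings occur on simply connected coboundaries. Edmonds \cite{E} deduced that $\beta(M)\le 2$ for every homology lens space, that is, whenever $H_1(M)$ is finite cyclic. He used this to embed all such manifolds in a few fixed $4$-manifolds.

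It is natural to ask whether the linking form governs all topological coboundaries in this way. Let $\Theta$ be the group of oriented rational homology $3$-spheres, under connected sum, modulo topological rational homology cobordism. The linking form defines a surjection
$$\lambda:\Theta\longrightarrow{\mathcal W}(\Q/\Z)$$
onto the Witt group of linking forms, a group of exponent $4$. Whether $\lambda$ is an isomorphism has been an open question; see Kim and Livingston \cite{KL}. Every Witt class is represented by a sum of two lens spaces. So if $\lambda$ were injective, the theorem of Edmonds would give $\beta(M)\le4$ for all $M$. It will be shown here that $\lambda$ is neither injective nor split, and that $\beta$ is unbounded.

In the smooth category much is known from gauge theory. For instance, Lisca \cite{Lis} determined which sums of lens spaces bound smooth rational homology balls. In the topological category one has the invariants $\rho(M,\chi)$ of Casson and Gordon \cite{CG1,CG2}. To apply them to a coboundary $W$ one must control the homology of a cyclic cover of $W$. The usual arguments need an extra hypothesis: that $\pi_1(M)\to\pi_1(W)$ is onto, that the homology of $W$ mod $p$ is small, or that $W$ is a branched cover along an orientable surface. We begin by showing that no such hypothesis is needed.

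\begin{thm}\label{cg} Let the rational homology sphere $M$ bound a compact oriented topological $4$-manifold $W$ with $b_1(W)=0$. If $\chi:H_1(M)\to\Q/\Z$ has prime power order and extends over $W$, then
$$|\rho(M,\chi)+\sigma(W)|\le b_2(W)+1+\dim H_1(M;\C^\chi).$$
\end{thm}

The twisted homology of $W$ can be very large for a particular extension of $\chi$. An average over all the extensions shows that it is small for at least one of them. Thus, for example, $L(9,1)$ bounds no topological rational homology ball, although its linking form is metabolic.

\begin{thm}\label{betti} Let $p$ be a prime and $n\ge1$.

{\rm(a)} If $p>6n$, then $\beta(\#_nL(p,1))=n$.

{\rm(b)} If $p\equiv3\bmod 4$ and $p$ divides $|H_1(M)|$ exactly once, then $\beta(\#_nM)\ge n/13$.
\end{thm}

The same averaging, applied when $W$ has several boundary components, gives homomorphisms defined on all of $\Theta$. These yield our main results.

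\begin{thm}\label{summand} The lens spaces of prime order generate a direct summand of $\Theta$ isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$. All relations among their oriented homeomorphism classes follow from the relations $[L]+[-L]=0$. In particular, the kernel of $\lambda$ has infinite rank.
\end{thm}

\begin{thm}\label{order} For each prime $p\equiv3\bmod4$ there is a homomorphism $s_p:\Theta\to\Z$ such that $s_p(M)$ has the same parity as the exponent of $p$ in $|H_1(M)|$. Hence if $|H_1(M)|$ is not a sum of two squares, then $M$ has infinite order in $\Theta$. The surjection $\lambda$ does not split.
\end{thm}

Passing to double branched covers gives two consequences for knots in $S^3$.

\begin{cor}\label{knots} The determinant of a knot of finite order in the topological concordance group is a sum of two squares. Levine's surjection from the knot concordance group, smooth or topological, onto the algebraic concordance group does not split.
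\end{cor}

\begin{cor}\label{genus} The topological nonorientable $4$-genus of a sum of $n$ copies of the torus knot $T(2,p)$ is $n$ when $p$ is a prime greater than $6n$. For $n$ copies of the trefoil it is at least $n/13$.
\end{cor}

The closest earlier work on Corollary \ref{knots} is due to Livingston and Naik \cite{LN1,LN2}. They proved that a knot has infinite order if, for some $p\equiv3\bmod4$, the $p$-primary homology of its double branched cover is \emph{cyclic} of order an odd power of $p$. That hypothesis is not preserved by algebraic concordance, so it leaves the splitting problem open; see the survey \cite{Liv}. As for Corollary \ref{genus}, unboundedness was proved for ribbon surfaces by Gilmer and Livingston \cite{GL}, using Casson--Gordon invariants, and for smooth surfaces by Batson \cite{Ba}, using Heegaard Floer homology.

We do not determine $\Theta$ completely. Nor does Corollary \ref{knots} cover every knot of algebraic order four, since the determinant of such a knot can be a sum of two squares.

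All manifolds below are compact, oriented and topological unless we say otherwise, and betti numbers are rational. We use freely that a compact manifold has the homotopy type of a finite complex. We also use that a connected $4$-manifold is smoothable away from a point, so that arcs and circles can be given tubular neighborhoods, and that locally flat surfaces have normal bundles \cite{FQ}.

\section{Linking Forms and Signature Invariants}

Here we fix notation and recall the standard facts relating the invariants of a $4$-manifold to those of its boundary. Fix a prime $p$. We call a $4$-manifold $W$ \emph{admissible} if it is connected, $b_1(W)=0$, and $\partial W$ is a nonempty union of rational homology spheres.

\subsection{Characters and linking forms}

For a space $Y$ with $H_1(Y)$ finite, put
$$C(Y)={\rm Hom}(H_1(Y),\Z[1/p]/\Z).$$
Its elements will be called \emph{characters}. If $Y$ is a union of rational homology spheres, the linking form identifies $C(Y)$ with the $p$-primary part of $H_1(Y)$. So $C(Y)$ carries a nonsingular symmetric form $\ell$ with values in $\Q/\Z$. For admissible $W$, let $\Lambda(W)$ be the image of the restriction map $C(W)\to C(\partial W)$.

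\begin{lem}\label{lagr} If $W$ is admissible and $\Lambda=\Lambda(W)$, then $\Lambda\subset\Lambda^\perp$, and $\Lambda^\perp/\Lambda$ can be generated by $b_2(W)$ elements.
\end{lem}

\begin{proof} Duality identifies ${\rm Hom}(H_1(W),\Q/\Z)$ with the torsion subgroup $T$ of $H_2(W,\partial W)$. Up to sign it identifies restriction with the boundary map. Thus $\Lambda$ is the $p$-primary part of $\partial T$. A class in $H_1(\partial W)$ is killed by all the restricted homomorphisms exactly when it vanishes in $H_1(W)$. Thus $\Lambda^\perp$ is the $p$-primary part of $\partial H_2(W,\partial W)$. Finally, $H_2(W,\partial W)/T$ is free of rank $b_2(W)$.
\end{proof}

The Witt group of linking forms on $p$-groups is isomorphic to the Witt group of $\F_p$ (see \cite{AHV}). For $p\equiv3\bmod4$ it is $\Z/4$. A metabolic form has square order, so the two generators of $\Z/4$ are the classes of the forms whose order is an odd power of $p$.

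\subsection{Weights}

Let $Y$ be a connected finite complex with $H_1(Y)$ finite and with base point $y$. A character $\chi$ determines a local system $\C^\chi$ with holonomy $\exp(2\pi i\chi)$. Define the \emph{weight} of $\chi$ by
$$m(\chi)=m(Y,\chi)=\dim H_1(Y,y;\C^\chi).$$
Then $m(0)=0$, while $m(\chi)=1+\dim H_1(Y;\C^\chi)>0$ for $\chi\ne0$. Weights add under wedge sum, and hence under connected sum of $3$-manifolds. Every nonzero character of a lens space has weight $1$.

\begin{lem}\label{rank} Let $W$ be admissible, with boundary components $M_1,\dots,M_n$. Let $\psi\in C(W)$, and put $\chi_i=\psi|M_i$. Then the hermitian intersection pairing on $H_2(W;\C^\psi)$ has rank
$$b_2(W)+2m(\psi)-\sum_i m(\chi_i).$$
\end{lem}

\begin{proof} This is clear for $\psi=0$, so suppose $\psi\ne0$. Use coefficients $\C^\psi$, and put $h_j=\dim H_j(W)$, $\eta=\dim H_1(\partial W)$ and $z=\dim H_0(\partial W)$. Then $h_0=0$, and $\dim H_j(W,\partial W)=h_{4-j}$ by duality. The rank $r$ in question is that of the first map in the exact sequence
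$$H_2(W)\to H_2(W,\partial W)\to H_1(\partial W)\to H_1(W)\to H_1(W,\partial W)\to H_0(\partial W)\to0.$$
So $r=h_2-\eta+h_1-h_3+z$. Since $b_3(W)=n-1$, the Euler characteristic gives $h_2-h_1-h_3=2+b_2(W)-n$. Therefore
$$r=b_2(W)+2(1+h_1)-(\eta+n-z).$$
Exactly $n-z$ of the $\chi_i$ are nonzero, so $\eta+n-z=\sum m(\chi_i)$.
\end{proof}

\subsection{Signatures}

For a character $\chi$ of a closed $3$-manifold $M$ we write $\rho(\chi)=\rho(M,\chi)\in\Q$ for the Casson--Gordon signature invariant \cite{CG1,CG2}. We choose its sign so that, in the situation of Lemma \ref{rank},
\begin{equation}\label{defect}
\sigma_\psi(W)-\sigma(W)=\sum_i\rho(\chi_i),
\end{equation}
where $\sigma_\psi$ is the signature of the twisted intersection pairing. This formula holds for topological $W$, because the signature of a closed topological $4$-manifold is unchanged by such twisting. The invariant vanishes for $\chi=0$, adds under connected sum, and changes sign with the orientation.

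Suppose that $M$ is $d$-surgery on a knot $J$, with $d>0$, and that $\chi$ takes the meridian to $a/d$, with $0<a<d$. The surgery formula (\cite[Lemma 3.1]{CG2}; see also \cite{G}) is
\begin{equation}\label{surgery}
\rho(M,\chi)=\sigma_J(e^{2\pi ia/d})-1+\frac{2a(d-a)}{d},
\end{equation}
where $\sigma_J$ is the Levine--Tristram signature. We orient $L(d,1)$ as $d$-surgery on the unknot. The average of $\rho$ over the nonzero characters of $L(p,1)$ is then $(p-2)/3$.

\section{Extensions of Small Weight}

In this section we show that a character that extends at all has an extension whose weight is no larger than its own.

\begin{thm}\label{ext} Let $g:Y\to W$ be a map of connected finite complexes with finite first homology, and let $\psi_0\in C(W)$. Then there is $\psi\in C(W)$ such that $g^*\psi=g^*\psi_0$ and $m(W,\psi)\le m(Y,g^*\psi)$.
\end{thm}

\begin{proof} Using a mapping cylinder and then collapsing edges, we may assume that $Y$ is a subcomplex of $W$ containing every vertex. By the exact sequence of the triple $(W,Y,y)$, it is enough to find $\psi$, equal to $\psi_0$ on $Y$, with $H_1(W,Y;\C^\psi)=0$. Let $k$ be the number of $1$-cells outside $Y$. We may assume that $k>0$.

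Let $A$ be the largest $p$-group quotient of $H_1(W)$. Let $A_0\subset A$ be the image of $H_1(Y)$, and put $B=A/A_0$. Each $\psi\in C(W)$ gives a ring homomorphism $e_\psi:\Z[A]\to\C$, with $e_\psi(a)=\exp(2\pi i\psi(a))$ for $a\in A$. In particular $e_0$ is the augmentation. Let $D$ be the matrix of the boundary map
$$C_2(W,Y;\Z[A])\longrightarrow C_1(W,Y;\Z[A])=\Z[A]^k.$$
There are no relative $0$-cells, so $H_1(W,Y;\C^\psi)$ is the cokernel of $e_\psi(D)$.

The integer matrix $e_0(D)$ presents the finite group $H_1(W,Y)$. This group has order $u|B|$, with $u$ prime to $p$, and its order is the greatest common divisor of the $k\times k$ minors of $e_0(D)$. So some integer linear combination $f\in\Z[A]$ of the $k\times k$ minors of $D$ satisfies $e_0(f)=u|B|$. Whenever $e_\psi(f)\ne0$, the matrix $e_\psi(D)$ has rank $k$ and $H_1(W,Y;\C^\psi)=0$.

Let $B^*\subset C(W)$ be the group of characters that vanish on $Y$. If $\alpha\in B^*$ is nonzero, then $H_0(W;\C^\alpha)=0$, so $H_1(W,Y;\C^\alpha)$ maps onto $H_0(Y;\C)=\C$. Hence $e_\alpha(f)=0$.

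Now let $f_0\in\Z[A_0]$ be the part of $f$ supported on $A_0$. By orthogonality of characters,
\begin{equation}\label{average}
\frac1{|B|}\sum_{\alpha\in B^*}e_{\phi+\alpha}(f)=e_\phi(f_0)\qquad\text{for every }\phi\in C(W).
\end{equation}
Taking $\phi=0$ shows that $e_0(f_0)=u$. Next take $\phi=\psi_0$. The right side of (\ref{average}) lies in $\Z[\zeta]$, for a root of unity $\zeta$ of $p$-power order. The ring homomorphism $\Z[\zeta]\to\F_p$ with $\zeta\mapsto1$ sends it to $u\ne0$. So some term on the left is nonzero, and the corresponding $\psi=\psi_0+\alpha$ is the required character.
\end{proof}

\begin{cor}\label{key} Let $W$ be admissible, with boundary components $M_1,\dots,M_n$, and let $I\subset\{1,\dots,n\}$ be nonempty. Given an element of $\Lambda(W)$, there is an element $(\chi_1,\dots,\chi_n)\in\Lambda(W)$ that has the same coordinates for $i\in I$ and satisfies
$$\Bigl|\sigma(W)+\sum_{i=1}^n\rho(\chi_i)\Bigr|+\sum_{i\notin I}m(\chi_i)\le b_2(W)+\sum_{i\in I}m(\chi_i).$$
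\end{cor}

\begin{proof} Choose paths to a base point, so as to map the wedge of the $M_i$, $i\in I$, into $W$. Theorem \ref{ext} gives $\psi\in C(W)$, with the prescribed restrictions to these components, such that $m(\psi)\le\sum_{i\in I}m(\chi_i)$. Put $\chi_i=\psi|M_i$ for all $i$. By Lemma \ref{rank} the twisted intersection pairing has rank at most
$$b_2(W)+\sum_{i\in I}m(\chi_i)-\sum_{i\notin I}m(\chi_i).$$
Its signature is given by (\ref{defect}).
\end{proof}

Theorem \ref{cg} is the case $n=1$. Indeed, if a character of $p$-power order extends over $W$, then the $p$-primary part of any extension is again an extension.

\section{First Applications}

Here we use Corollary \ref{key} to find lower bounds for $\beta$.

If $W$ is connected and $\partial W$ is a rational homology sphere, then $b_3(W)=b_1(W)$. Surgery on a circle of infinite order in $H_1(W)$ lowers both numbers by one and raises the Euler characteristic by two. It therefore leaves $b_2(W)$ unchanged. So $\beta(M)$ is always attained by an admissible manifold.

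\begin{cor} The lens space $L(9,1)$ represents a nonzero element of the kernel of $\lambda$.
\end{cor}

\begin{proof} The subgroup of order $3$ is the unique metabolizer of the linking form. By Lemma \ref{lagr}, a character of order $3$ would extend over any rational homology ball bounded by $L(9,1)$. Such a character has $\rho=3$ by (\ref{surgery}), while Theorem \ref{cg} would give $|\rho|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}(a)] A boundary sum of disk bundles over $S^2$ shows that $\beta\le n$. Suppose that $\#_nL(p,1)$ bounds an admissible $W$ with $k=b_2(W)<n$. By Lemma \ref{lagr} there is a nonzero $\chi\in\Lambda(W)$. Say it is nonzero on exactly $s\ge1$ summands. Each nonzero multiple $a\chi$ extends over $W$ and has weight $s$, so $\rho(a\chi)\le 2k+s$ by Theorem \ref{cg}. Averaging over $a=1,\dots,p-1$ gives $s(p-2)/3\le2k+s$. Thus $s(p-5)\le6k$, and $p\le6k+5<6n$. This is a contradiction.
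\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}(b)] Let $k=\beta(\#_nM)$. Attaching $3$-handles along the connected sum spheres gives an admissible $W$ with $b_2(W)=k$ whose boundary is $n$ copies of $M$. Then $C(\partial W)=\F_p^n$, and $\ell$ is a nonzero multiple of the dot product. Let $d=\dim\Lambda(W)$. Lemma \ref{lagr} gives $n\le2d+k$, so it suffices to prove that $d\le6k$. We may assume that $d>0$.

After reordering the components we can write $\Lambda(W)=\{(x,xA):x\in\F_p^d\}$ for a $d\times(n-d)$ matrix $A$. Since $\Lambda(W)$ is isotropic, $AA^T=-1$. The nonzero characters of $M$ are Galois conjugate, so they all have the same positive weight. Corollary \ref{key}, with $I=\{1,\dots,d\}$, therefore gives
$$|xA|\le|x|+k\qquad\text{for all }x\in\F_p^d,$$
where $|\cdot|$ counts nonzero coordinates.

Choose the coordinates of $x$ independently at random. With probability $1/2$ a coordinate is set equal to zero, and otherwise it is chosen uniformly from $\F_p$. A linear form involving exactly $w$ coordinates is then nonzero with probability $(1-1/p)(1-2^{-w})$. Suppose that $A$ has $a$ columns with exactly one nonzero entry and $b$ columns with more than one. Taking expectations gives $(1-1/p)(a/2+3b/4-d/2)\le k$, and so
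$$2a+3b-2d\le6k.$$

Let $A'$ consist of the $b$ columns of the second kind. Then $A'A'^T$ is diagonal. Its $i$th diagonal entry is $-1-\sum_jA_{ij}^2$, where $j$ runs over the columns of the first kind. Since $-1$ is not a square mod $p$, this entry can vanish only if at least two of those $A_{ij}$ are nonzero. At least $d-b$ diagonal entries do vanish, because the rank is at most $b$. Hence $a\ge2(d-b)$, and
$$6k\ge 2a+3b-2d\ge\tfrac32(a+2b)-2d\ge d,$$
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}] The genus in question is the least value of $b_1(F)$, where $F\subset B^4$ is a connected, locally flat, nonorientable surface bounded by the knot. The double cover of $B^4$ branched along $F$ is an oriented $4$-manifold with $b_1=0$, by Smith theory (see \cite{GL}). Its Euler characteristic is $1+b_1(F)$, so its second betti number is $b_1(F)$. For a sum of $n$ copies of $T(2,p)$ its boundary is $\pm\#_nL(p,1)$, and Theorem \ref{betti} gives both lower bounds. The upper bound holds because $T(2,p)$ bounds a M\"obius band.
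\end{proof}

\section{Weighted Linking Forms}

Here we describe the group in which our cobordism invariants take their values. A linking form can usually be split into orthogonal summands in many ways. Recording weights removes this freedom.

By a \emph{weighted form} we mean a finite abelian $p$-group $V$ together with a nonsingular symmetric form $\ell:V\times V\to\Q/\Z$ and functions
$$m:V\to\Z_{\ge0},\qquad \rho:V\to\Q,$$
such that $m(0)=\rho(0)=0$ and $m(v)>0$ for $v\ne0$. An isomorphism must preserve all of this structure. The \emph{sum} $V\oplus V'$ is the orthogonal sum, with
$$m(v+v')=m(v)+m(v'),\qquad\rho(v+v')=\rho(v)+\rho(v')$$
for $v\in V$ and $v'\in V'$. The \emph{reverse} of $V$ is $-V=(V,-\ell,m,-\rho)$. A nonzero weighted form is \emph{indecomposable} if it is not a sum of two nonzero ones.

The next argument is modeled on Kneser's proof \cite{Kn} that a definite lattice has a unique orthogonal decomposition.

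\begin{lem}\label{unique} Every weighted form is a sum of indecomposable ones, and the summands are unique up to order.
\end{lem}

\begin{proof} Existence is clear by finiteness. Suppose that $V=\bigoplus A_i=\bigoplus B_j$ are two such decompositions. If $v\in V$ lies in no $A_i\cap B_j$, then it has at least two nonzero components in one of the decompositions. So it is a sum of elements of smaller weight. By induction on weight, the subgroups $A_i\cap B_j$ generate $V$.

It follows that $A_i=\bigoplus_j(A_i\cap B_j)$. This is a sum of weighted forms, since it is a restriction of the decomposition $\bigoplus B_j$. Therefore each $A_i$ lies in some $B_j$. By symmetry the two families coincide.
\end{proof}

Let ${\mathcal G}_p$ be the abelian group generated by the isomorphism classes of weighted forms, with the relations $[V\oplus V']=[V]+[V']$ and $[-V]=-[V]$. Lemma \ref{unique} determines its structure at once.

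\begin{cor}\label{structure} The group ${\mathcal G}_p$ is a direct sum of cyclic groups. It has one summand $\Z$ for each pair $\{V,-V\}$ of nonisomorphic indecomposable weighted forms, and one summand $\Z/2$ for each indecomposable $V$ with $V\cong-V$.
\end{cor}

\section{Cobordism Invariants and Applications}

Here we attach a weighted form to each rational homology sphere, and show that this defines a homomorphism $\Theta\to{\mathcal G}_p$.

\subsection{Cores}

By a \emph{rational cobordism} we mean an admissible manifold with $b_2=0$. It may have any positive number of boundary components. Gluing two rational cobordisms along one boundary component gives another, as long as some boundary remains. By Lemma \ref{lagr}, a rational cobordism satisfies $\Lambda(W)=\Lambda(W)^\perp$.

Let $M$ be a rational homology sphere. Call a subgroup $P\subset C(M)$ \emph{realized} if it is the image of $C(W)\to C(M)$ for some rational cobordism $W$ having $M$ as a boundary component. For instance, $M\times[0,1]$ realizes $C(M)$. An element of $C(M)\subset C(\partial W)$ is orthogonal to $\Lambda(W)$ exactly when it is orthogonal to $P$. Hence
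\begin{equation}\label{perp}
\Lambda(W)\cap C(M)=P^\perp,
\end{equation}
and in particular $P^\perp\subset P$.

Choose a realized subgroup $P$ that is minimal under inclusion. Put $V=P/P^\perp$, with the nonsingular form induced by $\ell$. For a coset $v\in V$, let $m(v)$ be the least weight of a character in $v$, and call the characters of that weight in $v$ the \emph{lightest} ones. Let $R(v)\subset\Q$ be the set of values of $\rho$ on the lightest characters, and put
$$\rho(v)=\tfrac12\bigl(\max R(v)+\min R(v)\bigr).$$
Only the zero character has weight zero, so this makes $V$ a weighted form. We call it a \emph{core} of $M$. Note that $-V$ is a core of $-M$, and that
\begin{equation}\label{size}
|C(M)|=|V|\cdot|P^\perp|^2.
\end{equation}
The device of passing to a minimal image is analogous to the one used by Hendricks, Hom and Lidman \cite{HHL} to define connected Heegaard Floer homology.

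\begin{prop}\label{pants} Suppose that $[M_1]+[M_2]+[M_3]=0$ in $\Theta$, and let $V_i$ be any core of $M_i$. Then there are decompositions of weighted forms
$$V_1=V_{12}\oplus V_{13},\qquad V_2=V_{21}\oplus V_{23},\qquad V_3=V_{31}\oplus V_{32}$$
such that $V_{ji}\cong-V_{ij}$.
\end{prop}

\begin{proof} Write $V_i=P_i/P_i^\perp$. We first find one rational cobordism that realizes all three subgroups $P_i$.

Let $W_i$ realize $P_i$. We may assume that $W_i$ has exactly one boundary component other than $M_i$. If it has none, remove a ball. If it has several, join them by removing neighborhoods of arcs. Neither operation changes $H_1$ or $H_2$. Doubling $W_i$ along this other component gives a rational cobordism $E_i$ with boundary $M_i\sqcup-M_i$. Every character of $E_i$ restricts on $M_i$ to an element of $P_i$.

Now $M_1\#M_2\#M_3$ bounds a rational homology ball. Attach two $3$-handles to obtain a rational cobordism with boundary $M_1\sqcup M_2\sqcup M_3$, and then attach each $E_i$ along its end $-M_i$. Call the result $W$. The image of $C(W)$ in $C(M_i)$ is realized and lies in $P_i$. By minimality it equals $P_i$.

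By (\ref{perp}), $\Lambda(W)$ contains each $P_i^\perp$. It is therefore the full preimage of a subgroup
$$L\subset V_1\oplus V_2\oplus V_3.$$
The subgroup $L$ is isotropic, projects onto each $V_i$, and meets each $V_i$ in zero. It has the following two properties, and also those obtained by permuting the indices.

\medskip
(A) \emph{If $(v_1,v_2,v_3)\in L$, then $m(v_1)\le m(v_2)+m(v_3)$. In the case of equality, $-R(v_2)-R(v_3)\subset R(v_1)$.}

\medskip
(B) \emph{For every $v_1\in V_1$ and every $r\in R(v_1)$ there is $(v_1,v_2,v_3)\in L$ with $m(v_1)=m(v_2)+m(v_3)$ and $r\in-R(v_2)-R(v_3)$.}

\medskip
To prove (A), choose any lightest characters $\chi_2\in v_2$ and $\chi_3\in v_3$, and apply Corollary \ref{key} with $I=\{2,3\}$. The resulting character $\chi_1$ lies in $v_1$, since $L\cap V_1=0$. It satisfies
$$|\rho(\chi_1)+\rho(\chi_2)+\rho(\chi_3)|+m(\chi_1)\le m(v_2)+m(v_3).$$
Both assertions follow, because $m(v_1)\le m(\chi_1)$.

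To prove (B), choose a lightest $\chi_1\in v_1$ with $\rho(\chi_1)=r$, and apply Corollary \ref{key} with $I=\{1\}$. Let $v_2$ and $v_3$ be the cosets of the resulting characters $\chi_2$ and $\chi_3$. Using (A), we have
$$|r+\rho(\chi_2)+\rho(\chi_3)|+m(\chi_2)+m(\chi_3)\le m(v_1)\le m(v_2)+m(v_3).$$
So $\chi_2$ and $\chi_3$ are lightest, the first term vanishes, and equality holds throughout.

Let $L_{ij}=L\cap(V_i\oplus V_j)$, and let $V_{ij}$ be its projection to $V_i$. Then $L_{ij}$ is the graph of a group isomorphism $V_{ij}\to V_{ji}$, which we write as $a\mapsto\bar a$. Since $L$ is isotropic, this isomorphism changes the sign of $\ell$, and $V_{ij}$ is orthogonal to $V_{ik}$ when $j\ne k$. Applying (A) in both directions gives
\begin{equation}\label{bar}
m(\bar a)=m(a),\qquad R(\bar a)=-R(a).
\end{equation}

Next we show that every $v\in V_i$ lies in $V_{ij}+V_{ik}$, where $\{i,j,k\}=\{1,2,3\}$. We use induction on $m(v)$, for the three values of $i$ at once. Say $i=1$, and take a triple $(v,v_2,v_3)$ from (B). If $v_3=0$, then $v\in V_{12}$. Otherwise $m(v_2)<m(v)$, so $v_2\in V_{21}+V_{23}$ by induction. We can then subtract elements of $L_{12}$ and $L_{23}$ from the triple to make its second coordinate zero. What remains lies in $L_{13}$, so $v\in V_{12}+V_{13}$.

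Thus $V_i$ is the sum of the mutually orthogonal subgroups $V_{ij}$ and $V_{ik}$. Since $\ell$ is nonsingular on $V_i$, the sum is direct and $\ell$ is nonsingular on each summand.

Finally we show that for $a\in V_{ij}$ and $b\in V_{ik}$,
\begin{equation}\label{add}
m(a+b)=m(a)+m(b),\qquad R(a+b)=R(a)+R(b).
\end{equation}
We use induction on $m(a+b)$, again for all $i$ at once. Say $a\in V_{12}$ and $b\in V_{13}$. We may assume that both are nonzero. The triple $(a+b,\bar a,\bar b)$ lies in $L$, so (A) and (\ref{bar}) give $m(a+b)\le m(a)+m(b)$.

Given $r\in R(a+b)$, the triple provided by (B) has the form
$$(a+b,\ \bar a+c,\ \bar b+\bar c)\qquad\text{with } c\in V_{23}.$$
Its last two coordinates are nonzero, because the sums are direct. Their weights add up to $m(a+b)$, so each weight is smaller than $m(a+b)$. By induction and (\ref{bar}),
$$m(a+b)=m(\bar a+c)+m(\bar b+\bar c)=m(a)+m(b)+2m(c).$$
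Hence $c=0$ and the first equation of (\ref{add}) holds. Moreover $r\in-R(\bar a)-R(\bar b)=R(a)+R(b)$. The opposite inclusion is the equality case of (A).

By (\ref{add}), the functions $m$ and $\rho$ are additive on $V_{ij}\oplus V_{ik}$. By (\ref{bar}), $V_{ji}\cong-V_{ij}$.
\end{proof}

\begin{thm}\label{hom} Up to isomorphism, a core of $M$ depends only on $[M]\in\Theta$. Taking its class defines a homomorphism $\Phi_p:\Theta\to{\mathcal G}_p$.
\end{thm}

\begin{proof} Suppose that $[M]=[M']$, and let $V$ and $V'$ be cores of $M$ and $M'$. Apply Proposition \ref{pants} to $M$, $-M'$ and $S^3$, with the cores $V$, $-V'$ and $0$. It gives $V\cong V'$. For a general triple the proposition gives $[V_1]+[V_2]+[V_3]=0$ in ${\mathcal G}_p$. Taking $M_3=-(M_1\#M_2)$ proves additivity.
\end{proof}

\subsection{Homology lens spaces}

Suppose that $H_1(M)=\Z/p$. The condition $P^\perp\subset P$ forces $P=C(M)$. So the core of $M$ at the prime $p$ is $C(M)$ itself, with its weights and Casson--Gordon invariants. It is indecomposable, because it has prime order. At every other prime the core is zero.

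\begin{proof}[Proof of Theorem \ref{summand}] We use the theorem of Atiyah and Bott \cite[Section 7]{AB} that signature invariants classify lens spaces. In the form we need, it says that two lens spaces of prime order are homeomorphic, preserving orientation, if some isomorphism of their character groups preserves $\rho$. So distinct oriented lens spaces of order $p$ have nonisomorphic cores.

Let $F$ be the abelian group generated by the oriented homeomorphism classes of lens spaces of prime order, with the relations $[L]+[-L]=0$. By Corollary \ref{structure}, the composite
$$F\longrightarrow\Theta\longrightarrow\bigoplus_p{\mathcal G}_p$$
is an isomorphism onto a direct summand. Hence $F\to\Theta$ is a split injection.

The lens space $L(p,q)$ admits an orientation reversing homeomorphism exactly when $q^2\equiv-1\bmod p$. This holds for infinitely many of our lens spaces and fails for infinitely many, so $F\cong\Z^\infty\oplus(\Z/2)^\infty$. Finally, $4F$ lies in the kernel of $\lambda$.
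\end{proof}

By the theorem of Boyer and Stong, homology lens spaces with the same linking form bound simply connected $4$-manifolds with exactly the same intersection pairings. Their classes in $\Theta$ can nevertheless be independent.

\begin{cor} For every prime $p$ there is an infinite family of homology lens spaces, all with the linking form of $L(p,1)$, that forms a basis of a free direct summand of $\Theta$.
\end{cor}

\begin{proof} For $j\ge1$, let $M_j$ be $p$-surgery on the sum of $j$ trefoils of signature $+2$. By (\ref{surgery}), the sum of $\rho$ over all characters of $M_j$ is positive and strictly increasing in $j$. So the cores of the manifolds $\pm M_j$ are pairwise nonisomorphic. Apply Theorem \ref{hom} and Corollary \ref{structure}.
\end{proof}

\subsection{Elements of finite order}

\begin{proof}[Proof of Theorem \ref{order}] Let $p\equiv3\bmod4$, and let $V$ be an indecomposable weighted form. If $|V|$ is an odd power of $p$, then the Witt class of $(V,\ell)$ is $1$ or $-1$ in $\Z/4$, and we let $\epsilon(V)$ be the corresponding integer $\pm1$. Otherwise we put $\epsilon(V)=0$. Since $\epsilon(-V)=-\epsilon(V)$, Corollary \ref{structure} shows that $\epsilon$ extends to a homomorphism ${\mathcal G}_p\to\Z$. Put $s_p=\epsilon\circ\Phi_p$.

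Modulo $2$, $s_p(M)$ is the exponent of $p$ in the order of a core of $M$. By (\ref{size}) this has the parity of the exponent of $p$ in $|H_1(M)|$. If $|H_1(M)|$ is not a sum of two squares, that exponent is odd for some $p\equiv3\bmod4$. Then $s_p(M)\ne0$, and $M$ has infinite order.

In particular, every $M$ whose linking form is Witt equivalent to that of $L(3,1)$ has infinite order. This Witt class has order $4$, so $\lambda$ does not split.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}] The double cover of $B^4$ branched along a locally flat slice disk is a rational homology ball \cite{CG1}. So the double branched cover $\Sigma(K)$ defines a homomorphism from the topological concordance group to $\Theta$. The determinant of $K$ is $|H_1(\Sigma(K))|$, and the first assertion follows from Theorem \ref{order}.

Now consider the algebraic concordance class of the Seifert matrix
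$$\left[\begin{matrix}-1&1\\0&5\end{matrix}\right].$$
Its Alexander polynomial $5t^2-11t+5$ has no roots on the unit circle, so all its signatures vanish. By Levine \cite{Le} the class has finite order. The determinant modulo rational squares is an invariant of algebraic concordance, and here it is $21$. Thus the exponent of $3$ in the determinant is odd for \emph{every} knot in this class. Every such knot has infinite order in the topological concordance group, and hence in the smooth one. A splitting would send the class to a knot of finite order.
\end{proof}

\begin{rmk} If $K$ has the Seifert matrix above, then $4K$ is algebraically slice and $s_3(\Sigma(4K))\ne0$. So $K\mapsto s_3(\Sigma(K))$ is an integer valued homomorphism on the topological concordance group that does not factor through algebraic concordance.
\end{rmk}

\end{document}
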